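\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\bE}{\mathbf E}
\newcommand{\bH}{\mathbf H}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}

\title[Absolute continuity of partially periodic operators]{Absolute continuity of partially periodic operators with slowly decaying coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

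\begin{abstract}
We study the spectrum of a Schr\"odinger operator whose potential is periodic in some directions and tends to zero in the others. We prove that it is purely absolutely continuous as soon as the potential is of short range in the non periodic directions, up to a regular long range part. This was known under super-exponential decay, whereas power decay was only known to exclude eigenvalues. The proof uses approximate complex geometric optics solutions on the unbounded period cell, controlled by a cut-off whose scale depends on the complex parameter. We give applications to the acoustic and Maxwell operators of open periodic waveguides and to the ballistic motion of guided states.
\end{abstract}

\maketitle

\section{Introduction}

Let $d,p\geq1$, let $\Gamma$ be a lattice of $\R^p$ and let $\Gamma^*:=\{m\in\R^p:\ m\cdot\Gamma\subset2\pi\Z\}$. Points of $\R^d\times\R^p$ are written $(x,y)$, we put $\jx:=(1+|x|^2)^{1/2}$, and \emph{periodic} always means $\Gamma$-periodic in $y$. Let $V,w\in L^\infty(\R^{d+p})$ be real and periodic, with $w$ bounded below by a positive constant. Assume that $V=V_0(x)+V_1(x,y)$ with $V_0\in C^1(\R^d;\R)$ and that, for some $\delta\in(0,1]$,
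\begin{equation}\label{hyp}
|V_0|\leq C\jx^{-\delta},\qquad |\nabla V_0|+|V_1|+|w-1|\leq C\jx^{-1-\delta}.
\end{equation}
The operator
\[
H:=w^{-1}(-\Delta+V),\qquad D(H)=H^2(\R^{d+p}),
\]
is self-adjoint in $L^2(\R^{d+p},w\,dx\,dy)$. The Floquet transform $f\mapsto(f_k)$ identifies it with the direct integral, over $k$ in a fundamental cell $\mathbb B$ of $\Gamma^*$, of
\[
H(k):=w^{-1}\big(-\Delta_x+(D_y+k)^2+V\big),\qquad D_y:=-i\nabla_y
\]
(see \cite[Section XIII.16]{RS}). These operators act on the unbounded cylinder $\Omega:=\R^d\times(\R^p/\Gamma)$, with domain $H^2(\Omega)$. The question addressed here is whether $H$ can have singular spectrum.

\subsection{Physical motivations}
For $w=1$, the operator $H$ describes an electron near a periodic wire or film. For $V=0$, it governs scalar waves in a periodically modulated fiber or grating surrounded by a homogeneous medium. The eigenfunctions of $H(k)$ are the guided modes. They may be embedded in the continuous spectrum of $H(k)$, and are then called bound states in the continuum. An eigenvalue of $H$ would be a wave that stays at one place of the guide, and singular continuous spectrum would indicate anomalous transport. Absolute continuity excludes both. It implies that every state leaves every bounded region as time tends to infinity.

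\subsection{Known results}
For potentials periodic in all directions, absolute continuity goes back to Thomas \cite{Th}. His proof continues the band functions to complex quasimomenta, and it relies on the compactness of the period cell. We refer to Kuchment \cite{Ku} for its many extensions and for the problems raised by waveguides. Surface states of partially periodic operators were studied by Davies and Simon \cite{DS}.

Filonov and Klopp \cite{FK1} proved that $-\Delta+V$ is purely absolutely continuous when $V$ is periodic in $y$ and decays super-exponentially in $x$. They obtained the analogous result for the isotropic Maxwell operator in \cite{FK2}. Fast decay lets them continue the resolvent of $H(k)$ across the continuous spectrum, so that embedded eigenvalues lie on analytic sets. For $|V|\leq C\jx^{-1-\delta}$ this continuation is not available. In that case Filonov \cite{Fi} proved that there are no eigenvalues. To our knowledge, singular continuous spectrum has not been excluded under any assumption of power decay. Related results concern periodic boundary conditions and leaky wires \cite{FS,EF}, and line defects of planar crystals \cite{HR}. Ballistic transport of surface states was obtained in \cite{BDMY} for potentials compactly supported in $x$.

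\subsection{Statement of the main results and applications}
Our main result is the following.

\begin{theorem}\label{t1}
Under assumption \eqref{hyp}, the spectrum of $H$ is purely absolutely continuous.
\end{theorem}

It follows from a description of the set of guided modes, which holds for systems and requires no self-adjointness. Let $\mathcal O\subset\C$ be open, let $N\geq1$, and let $q(\lambda)$ be a matrix potential such that $\lambda\mapsto\jx^{1+\delta}q(\lambda)$ is holomorphic from $\mathcal O$ to $L^\infty(\Omega;\C^{N\times N})$. With $V_0$ as in \eqref{hyp}, we define on $H^2(\Omega;\C^N)$
\begin{equation}\label{P}
P(k,\lambda):=-\Delta_x+(D_y+k)^2+V_0(x)-\lambda+q(\lambda),\qquad k\in\C^p,\ \lambda\in\mathcal O.
\end{equation}
The choice $q(\lambda)=V_1-\lambda(w-1)$ gives $P(k,\lambda)=w(H(k)-\lambda)$. We fix $\gamma\in\Gamma\setminus\{0\}$ and put $\theta:=\gamma/|\gamma|$. A set of points $(s,\lambda)\in\R^2$ is called \emph{thin} if it is contained in countably many graphs $\{s=\sigma(\lambda)\}$ of Lipschitz functions $\sigma:\R\to\R$.

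\begin{theorem}\label{t2}
For every $k^0\in\R^p$, the set
\[
\mathcal Z:=\big\{(s,\lambda)\in\R\times(\mathcal O\cap\R):\ \ker P(k^0+s\theta,\lambda)\neq\{0\}\big\}
\]
is thin.
\end{theorem}

We give three applications. The first one concerns acoustic waves.

\begin{corollary}\label{c1}
Let $w$ be as above. Let $b\in W^{2,\infty}(\R^{d+p})$ be periodic, bounded below by a positive constant, and such that $|b-1|+|\nabla b|+|\Delta b|\leq C\jx^{-1-\delta}$. Then $-w^{-1}\dive(b\nabla\,\cdot)$ has purely absolutely continuous spectrum in $L^2(\R^{d+p},w\,dx\,dy)$.
\end{corollary}

For the second one we take $d+p=3$. Let $\varepsilon,\mu\in W^{2,\infty}(\R^3)$ be periodic and bounded below by a positive constant. The Maxwell operator
\[
\mathcal M(\bE,\bH):=(i\varepsilon^{-1}\curl\bH,\,-i\mu^{-1}\curl\bE),\qquad D(\mathcal M)=H(\curl)^2,
\]
is self-adjoint for the norm $(\int\varepsilon|\bE|^2+\mu|\bH|^2)^{1/2}$, and its kernel consists of gradient fields.

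\begin{corollary}\label{c2}
If $\varepsilon-1$, $\mu-1$ and their derivatives of order at most two are $O(\jx^{-1-\delta})$, then the spectrum of $\mathcal M$ is purely absolutely continuous in $\R\setminus\{0\}$.
\end{corollary}

The third one says that guided states travel along every period. The numbers $|k+m|^2$, $m\in\Gamma^*$, are called the \emph{thresholds} of $H(k)$.

\begin{corollary}\label{c3}
Assume \eqref{hyp} with $w=1$, and let $f\in H^1(\R^{d+p})$ satisfy $(\theta\cdot y)f\in L^2$. Suppose that, for all $k$ in a set of positive measure, $f_k$ is not orthogonal to some eigenfunction of $H(k)$ whose eigenvalue is not a threshold. Then
\[
\liminf_{T\to\infty}T^{-1}\norm{(\theta\cdot y)e^{-iTH}f}_{L^2}>0.
\]
\end{corollary}

\subsection{Comments about the main results and the applications}
Theorem \ref{t1} and Corollary \ref{c2} replace the super-exponential decay of \cite{FK1,FK2} by the short range condition. Theorem \ref{t1} also covers every periodic $V\in C^1$ with $|V|\leq C\jx^{-\delta}$ and $|\nabla V|\leq C\jx^{-1-\delta}$, by taking for $V_0$ the mean of $V$ in $y$. For such long range potentials, the absence of eigenvalues also seems to be new.

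One step is related to an idea of Kian \cite{Ki}, introduced for the Calder\'on problem in a waveguide. He constructs complex geometric optics (CGO) solutions directly on an unbounded cylinder. The exponential weight acts in a bounded direction. The unbounded direction is handled by a cut-off $\chi(\rho^{-1/4}x_3)$, whose scale is tied to the complex parameter $\rho$ so that its cost is outweighed by the gain in that parameter.

The cell $\Omega$ is also an unbounded cylinder, and a Bloch wave with quasimomentum $k+\zeta\theta$, $\zeta\in\C$, is a CGO solution with a linear weight in the periodic direction. We use a loosely analogous cut-off with a small parameter, and we apply it once at every order in $\zeta$. If $\mathcal Z$ is not thin, it contains a point where the equation has a formal power series solution in $\zeta$. Each coefficient loses a factor $\jx$. A cut-off at scale $R\sim|\zeta|^{-1}$ compensates this loss and yields a solution up to an error $e^{-c/|\zeta|}$. A nonzero holomorphic function in a half-disc cannot be that small. Thus we only need analyticity on one side of the real axis, and this is what removes the need for exponential decay.

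The other tools are classical. Section \ref{s2} is in the line of \cite{Th,Fi}. The identity of Section \ref{s3} belongs to Kato's energy method \cite{Ka}, in a form close to \cite{Da}, and the decay of eigenfunctions that it gives is of the type found by Froese and Herbst \cite{FH}. The last step is the logarithmic integral argument behind the Watson--Carleman uniqueness theorem \cite{Ko}.

We do not claim that the exponent $1+\delta$ in \eqref{hyp} is optimal. The medium must be homogeneous as $|x|\to\infty$, so defects in a fully periodic crystal are not covered.

\subsection{Outline}
Section \ref{s2} gives a lower bound for $P$ at complex quasimomenta. Section \ref{s3} contains a Carleman estimate in the unbounded directions. We use it in Section \ref{s4} to build the approximate CGO solutions. Theorems \ref{t1} and \ref{t2} are proved in Section \ref{s5}, and the corollaries in Section \ref{s6}.

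\section{Estimate at complex quasimomenta}\label{s2}

We write $\norm{\cdot}$ and $(\cdot,\cdot)$ for the norm and the scalar product of $L^2(\Omega)$, and we set
\[
r:=|x|,\qquad\varrho:=\jx^{-(1+\delta)/2},\qquad h:=-\Delta_x+V_0 .
\]
In the expansion $u=\sum_{m\in\Gamma^*}u_m(x)e^{im\cdot y}$, the operator $P(k,\lambda)-q(\lambda)$ acts on $u_m$ as
\[
h-\nu_m,\qquad \nu_m=\nu_m(k,\lambda):=\lambda-(k+m)\cdot(k+m).
\]
A real point $(k,\lambda)$, $\lambda\in\mathcal O$, is called \emph{non threshold} if $\nu_m\neq0$ for all $m$. It is called \emph{regular} if, in addition, $\theta\cdot(k+m)\neq0$ for all $m$.

Let $\Phi$ be bounded above with $|\nabla\Phi|\leq1$. Integrating $Pu$ against $e^{2\Phi}\bar u$ gives
\begin{equation}\label{ell}
\norm{e^\Phi\nabla u}\leq C\big(\norm{e^\Phi Pu}+\norm{e^\Phi u}\big),\qquad u\in H^2(\Omega),
\end{equation}
locally uniformly in $(k,\lambda)$. We also use the interior version of \eqref{ell}, and the fact that $u,Pu\in L^2(\Omega)$ imply $u\in H^2(\Omega)$. The goal of this section is the following estimate.

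\begin{theorem}\label{t3}
Let $(k,\lambda)$ be regular. There exist $\eta>0$ and a holomorphic function $D\not\equiv0$ on $\mathbb D_+:=\{|\zeta|<\eta,\ \im\zeta>0\}$ such that
\begin{equation}\label{low}
|D(\zeta)|\,\norm{\varrho u}\leq\norm{\varrho^{-1}P(k+\zeta\theta,\lambda)u},\qquad\zeta\in\mathbb D_+,\ u\in H^2(\Omega).
\end{equation}
\end{theorem}

We need the limiting absorption principle for $h$, see \cite{IS,La} or \cite[Chapter 11]{Ya}.

\begin{lemma}\label{lap}
Let $V_0$ satisfy \eqref{hyp}, let $\alpha>1/2$ and let $I\subset(0,\infty)$ be compact. Then $\jx^{-\alpha}(h-\nu)^{-1}\jx^{-\alpha}$ is bounded on $L^2(\R^d)$, uniformly for $\re\nu\in I$ and $\im\nu\neq0$.
\end{lemma}

Fix a regular point $(k,\lambda)$ and put $\kappa^2:=\min_m|\nu_m|>0$, $q:=q(\lambda)$ and $P_\zeta:=P(k+\zeta\theta,\lambda)$. After moving a compactly supported part of $V_0$ into $q$, we may assume in this section that $|V_0|\leq\kappa^2/4$. Since $\theta\cdot\Gamma^*\subset2\pi|\gamma|^{-1}\Z$, there is $\eta_0>0$ such that $|\theta\cdot(k+m)|\geq2\eta_0$ for all $m$. Let $S:=\{|\re\zeta|<\eta_0,\ \im\zeta>0\}$.

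\begin{lemma}\label{l1}
For $\zeta\in S$, the operator $P_\zeta-q:H^2(\Omega)\to L^2(\Omega)$ has an inverse $G(\zeta)$, holomorphic in $\zeta$, and
\begin{equation}\label{thomas}
\norm{G(\zeta)}_{\mathcal B(L^2)}\leq(2\eta_0\im\zeta)^{-1}.
\end{equation}
Moreover, there is $\eta\in(0,\eta_0)$ such that $M(\zeta):=\jx^{-1/2-\delta/4}G(\zeta)\varrho$ is bounded in $\mathcal B(L^2,H^1)$, uniformly on $\mathbb D_+$.
\end{lemma}

\begin{proof}
On the $m$-th mode, $P_\zeta-q$ acts as $h-\nu_m(\zeta)$ with $\nu_m(\zeta):=\nu_m-2\zeta\,\theta\cdot(k+m)-\zeta^2$. We have
\[
|\im\nu_m(\zeta)|=2\im\zeta\,|\theta\cdot(k+m)+\re\zeta|\geq2\eta_0\im\zeta .
\]
As $h$ is self-adjoint, the first statement follows.

Since $1+|k+m|\leq C|\nu_m|$, we can choose $\eta$ so that $|\nu_m(\zeta)-\nu_m|\leq|\nu_m|/2$ for all $m$ and all $|\zeta|<\eta$. If $\nu_m<0$, then $\re\nu_m(\zeta)\leq-\kappa^2/2$ and $(h-\nu_m(\zeta))^{-1}$ has norm at most $4\kappa^{-2}$. Only finitely many $\nu_m$ are positive, and Lemma \ref{lap} applies to them. Hence $M(\zeta)$ is bounded on $L^2$, and \eqref{ell} gives the bound in $H^1$.
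\end{proof}

\noindent\textbf{Proof of Theorem \ref{t3}.}
Let $\tilde q:=\varrho^{-2}q\in L^\infty$ and $K(\zeta):=\tilde q\varrho G(\zeta)\varrho$. Then $K(\zeta)=TM(\zeta)$, where the multiplication $T$ by $\tilde q\jx^{-\delta/4}$ is compact from $H^1(\Omega)$ to $L^2(\Omega)$. By \eqref{thomas}, $\norm{K(\zeta)}<1$ for large $\im\zeta$. The analytic Fredholm theorem shows that $I+K(\zeta)$ is invertible outside a discrete subset of $S$.

Write $T=\iota T_1+T_2$ with $T_1:H^1\to\C^n$, $\iota:\C^n\to L^2$ and $\norm{T_2M(\zeta)}\leq1/2$ on $\mathbb D_+$. Put
\[
L(\zeta):=T_1M(\zeta)(I+T_2M(\zeta))^{-1},\qquad D(\zeta):=\det(I_n+L(\zeta)\iota).
\]
These functions are bounded and holomorphic on $\mathbb D_+$. We have $I+K=(I+\iota L)(I+T_2M)$, so $I+K(\zeta)$ is invertible exactly when $D(\zeta)\neq0$. In particular $D\not\equiv0$. The identity $(I+\iota L)^{-1}=I-\iota(I_n+L\iota)^{-1}L$ and Cramer's rule give
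\[
\norm{(I+K(\zeta))^{-1}}\leq C|D(\zeta)|^{-1}.
\]
Now let $u\in H^2(\Omega)$ and $g:=\varrho^{-1}P_\zeta u$. We may assume that $g\in L^2$ and $D(\zeta)\neq0$. With $v:=\tilde q\varrho u$ we have
\[
\varrho u=\varrho G(\zeta)\varrho\,(g-v),\qquad\text{hence}\qquad(I+K(\zeta))v=K(\zeta)g .
\]
Since $\varrho G\varrho$ and $D$ are bounded on $\mathbb D_+$, we get $\norm{\varrho u}\leq C|D(\zeta)|^{-1}\norm g$. Multiplying $D$ by a constant, we obtain \eqref{low}.\qed

\section{Carleman estimate}\label{s3}

For $0<t\leq1$ and $0\leq a\leq1$, we use the radial weights
\[
\ell:=1+(tr)^\delta,\qquad W:=r\ell^{-1/\delta},\qquad\varphi:=\frac{ar}{1+tr}.
\]
The functions $W$ and $\varphi$ are bounded, and
\begin{equation}\label{W}
W'=\ell^{-1-1/\delta},\qquad W=r\ell W',\qquad|W''|\leq2W'/r,\qquad\ell^2W'\leq1 .
\end{equation}
Only the constants written $C_t$ may depend on $t$.

\begin{proposition}\label{p1}
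Let $(k_0,\lambda_0)$ be non threshold. There exist $a_0,t_0\in(0,1]$, $R_1,C>0$ and a neighborhood $U$ of $(k_0,\lambda_0)$ in $\R^p\times\C$ such that
\begin{equation}\label{car}
\begin{aligned}
\int_\Omega W'e^{2\varphi}|u|^2\leq{}&C\int_\Omega\jx^2\ell^2W'e^{2\varphi}|P(k,\lambda)u|^2\\
&+C\int_{r<R_1}|u|^2+C_t|\im\lambda|\,\norm u_{H^1}^2
\end{aligned}
\end{equation}
for all $(k,\lambda)\in U$, $a\in[0,a_0]$, $t\in(0,t_0]$ and $u\in H^2(\Omega)$.
\end{proposition}

\begin{proof}
Choose $\kappa>0$ and a relatively compact $U$ on which $|\re\nu_m|\geq\kappa^2$ for all $m$. Let $R_0\geq1$ be large and $t_0:=1/R_0$. For $r\geq R_0$ and $t\leq t_0$ we have
\begin{equation}\label{small}
r\ell\cdot r^{-1-\delta}=r^{-\delta}+t^\delta\leq2R_0^{-\delta}.
\end{equation}
We first consider a scalar function $u\in H^2(\R^d)$ vanishing for $r<R_0$, and a number $\nu$ with $|\re\nu|\geq\kappa^2$. We claim that, for $a_0$ small and $R_0$ large,
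\begin{equation}\label{scal}
\int W'e^{2\varphi}|u|^2\leq C\int r^2\ell^2W'e^{2\varphi}|(h-\nu)u|^2+C_t|\im\nu|\,\norm u_{H^1}^2,
\end{equation}
with $C$ depending only on $\kappa$.

Suppose that $\re\nu\leq-\kappa^2$. The weight $\Phi:=\varphi+\frac12\log W'$ satisfies $|\Phi'|\leq a+1/r\leq\kappa/2$ for $r\geq R_0$, and $|V_0|\leq\kappa^2/4$ there. Therefore
\[
\re\int e^{2\Phi}\bar u\,(h-\nu)u=\int|\nabla(e^\Phi u)|^2+(V_0-\re\nu-\Phi'^2)e^{2\Phi}|u|^2\geq\frac{\kappa^2}2\int e^{2\Phi}|u|^2 .
\]
This gives \eqref{scal}, because $r\ell\geq1$.

Suppose that $\re\nu\geq\kappa^2$. We regard
\[
v:=r^{\frac{d-1}2}e^\varphi u,\qquad g:=r^{\frac{d-1}2}e^\varphi(h-\re\nu)u
\]
as functions of $r$ with values in $L^2(\mathbb S^{d-1})$, whose norm and scalar product we write $|\cdot|_{\mathbb S}$ and $(\cdot,\cdot)_{\mathbb S}$. They satisfy
\[
-v''+r^{-2}\Lambda v+2\varphi'v'-\beta v=g,\qquad\beta:=\re\nu+\varphi'^2-\varphi''-V_0,
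\]
where $\Lambda:=-\Delta_{\mathbb S^{d-1}}+\frac14(d-1)(d-3)\geq-\frac14$, and $\Lambda=0$ if $d=1$. Pair this equation with $2Wv'$, take real parts and integrate. We obtain
\begin{equation}\label{id}
\begin{aligned}
\int\Big[(W'+4W\varphi')|v'|_{\mathbb S}^2&+\frac{2W-rW'}{r^3}(\Lambda v,v)_{\mathbb S}+\big(\partial_r(W\beta)v,v\big)_{\mathbb S}\Big]dr\\
&=2\re\int W(g,v')_{\mathbb S}\,dr .
\end{aligned}
\end{equation}
This holds for smooth compactly supported $u$. It extends by density, since all the weights are bounded for fixed $t$.

By \eqref{W}, we have $0\leq(2W-rW')r^{-3}\leq4W'/r$ for $r\geq1$, and $\partial_r(W\beta)=W'(\beta+r\ell\,\partial_r\beta)$. Since $\ell\leq2(1+tr)$, a direct computation gives $r\ell\,|(\varphi'^2-\varphi'')'|\leq20a$. Moreover $\varphi'\geq0$, $\varphi''\leq0$, and $|V_0|+r\ell|\partial_rV_0|\leq CR_0^{-\delta}$ by \eqref{hyp} and \eqref{small}. For $a_0$ small and $R_0$ large, the left side of \eqref{id} is therefore at least
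\[
\int W'\Big(|v'|_{\mathbb S}^2+\frac{\kappa^2}2|v|_{\mathbb S}^2\Big)dr .
\]
On the right side we write $(h-\re\nu)u=(h-\nu)u+i(\im\nu)u$. As $W^2/W'=r^2\ell^2W'$, the first term contributes at most
\[
\int W'|v'|_{\mathbb S}^2\,dr+\int r^2\ell^2W'e^{2\varphi}|(h-\nu)u|^2\,dx .
\]
The second one contributes at most $C_t|\im\nu|\norm u_{H^1}^2$. This proves \eqref{scal}.

Now let $u\in H^2(\Omega)$ vanish for $r<R_0$. We apply \eqref{scal} to the components of every $u_m$ and we sum, noting that $\im\nu_m=\im\lambda$. This gives \eqref{car} for $P-q$, without the integral over $r<R_1$. By \eqref{small}, $r\ell|q|\leq CR_0^{-\delta}$, so the contribution of $qu$ is absorbed by the left side for $R_0$ large.

For general $u$, we apply this estimate to $\chi_0(x)u$, where $\chi_0$ is smooth, vanishes for $r\leq R_0$ and equals $1$ for $r\geq R_0+1$. Let $R_1:=R_0+2$. On $\{r<R_1\}$, the functions $\ell$, $W'$ and $e^\varphi$ are bounded above and below uniformly in $a$ and $t$. The interior version of \eqref{ell} bounds $[P,\chi_0]u$ by the $L^2(\{r<R_1\})$ norms of $Pu$ and $u$, and \eqref{car} follows.
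\end{proof}

We draw two consequences. For $a\geq0$, we set
\[
|f|_a:=\norm{e^{a|x|}f},\qquad\norm u_a:=|u|_a+|\nabla u|_a .
\]

\begin{corollary}\label{cor1}
Let $z_0=(k_0,\lambda_0)$ be non threshold. Then $\ker P(z_0)$ has finite dimension. Let $\Pi$ be the orthogonal projection onto it. There exist $a_0,C>0$ and a real neighborhood $U_0$ of $z_0$ such that
\begin{equation}\label{main}
\norm u_a\leq C\,|\jx P(z)u|_a+C\norm{\Pi u},\qquad z\in U_0,\ a\in[0,a_0],\ u\in H^2(\Omega).
\end{equation}
\end{corollary}

\begin{proof}
Let $t\to0$ in \eqref{car}, and then in \eqref{ell} with $\Phi=\varphi$. For real $z\in U$ we get
\begin{equation}\label{loc}
\norm u_a\leq C\,|\jx P(z)u|_a+C\norm u_{L^2(r<R_1)} .
\end{equation}
By Rellich's theorem, the kernel has finite dimension. It remains to prove that $\norm u_{L^2(r<R_1)}\leq C(\norm{\jx P(z)u}+\norm{\Pi u})$ for $z$ near $z_0$. If this fails, there are $z_n\to z_0$ and $u_n$ such that
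\[
\norm{u_n}_{L^2(r<R_1)}=1,\qquad\norm{\jx P(z_n)u_n}+\norm{\Pi u_n}\to0 .
\]
By \eqref{loc}, $u_n$ is bounded in $H^1(\Omega)$. A weak limit $u$ satisfies $P(z_0)u=0$ and $\Pi u=0$, so $u=0$. But $\norm u_{L^2(r<R_1)}=1$ by Rellich's theorem, a contradiction.
\end{proof}

In particular, for $z\in U_0$, every $\psi\in\ker P(z)$ satisfies $\norm\psi_{a_0}\leq C\norm{\Pi\psi}$. Thus eigenfunctions decay exponentially, and $\Pi$ is injective on $\ker P(z)$.

\begin{corollary}\label{cor2}
Let $(k,\lambda_0)$ be non threshold. Let $\lambda_n\to\lambda_0$ in $\C$ and $u_n\in H^2(\Omega)$ satisfy
\[
\norm{\varrho u_n}=1,\qquad\norm{\varrho^{-1}P(k,\lambda_n)u_n}\to0,\qquad|\im\lambda_n|\,\norm{u_n}^2\to0 .
\]
Then a subsequence of $u_n$ converges in $L^2_{loc}$ to a nonzero element of $\ker P(k,\lambda_0)$.
\end{corollary}

\begin{proof}
The sequence is locally bounded in $H^1$. Hence a subsequence converges in $L^2_{loc}$ to a solution $u$ of $P(k,\lambda_0)u=0$. By \eqref{ell}, $|\im\lambda_n|\norm{u_n}_{H^1}^2\to0$. Since $\jx^2\ell^2W'\leq C_t\varrho^{-2}$, estimate \eqref{car} with $a=0$ gives, for each fixed $t$,
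\[
\limsup_n\int_\Omega W'|u_n|^2\leq C\norm u^2_{L^2(r<R_1)} .
\]
As $W'\geq c\varrho^2$, we have $u\neq0$. The constant $C$ does not depend on $t$, so Fatou's lemma and the limit $t\to0$ give $u\in L^2(\Omega)$. Hence $u\in H^2(\Omega)$.
\end{proof}

\section{Approximate CGO solutions}\label{s4}

We fix $k^0\in\R^p$. For $z=(s,\lambda)\in\R\times(\mathcal O\cap\R)$, we write
\[
P(z):=P(k^0+s\theta,\lambda),\qquad B(z):=2\theta\cdot(D_y+k^0+s\theta),
\]
so that
\begin{equation}\label{pencil}
P(k^0+(s+\zeta)\theta,\lambda)=P(z)+\zeta B(z)+\zeta^2 .
\end{equation}
A set $Y\subset\R^2$ is called \emph{horizontal} if every $z=(s,\lambda)\in Y$ is the limit of a sequence $z_n=(s_n,\lambda_n)\in Y$ such that $s_n\neq s$ and $(\lambda_n-\lambda)/(s_n-s)\to0$. This section is devoted to the following construction.

\begin{theorem}\label{t4}
Let $Y\subset\mathcal Z$ be a horizontal set of non threshold points on which $\dim\ker P(z)$ is constant, and let $z_0=(s_0,\lambda_0)\in Y$. There exist $c,C>0$ and, for every small $\zeta\in\C\setminus\{0\}$, a function $u_\zeta\in H^2(\Omega)$ such that
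\begin{equation}\label{cgo}
\norm{\varrho u_\zeta}\geq c,\qquad\norm{\varrho^{-1}P(k^0+(s_0+\zeta)\theta,\lambda_0)u_\zeta}\leq Ce^{-c/|\zeta|}.
\end{equation}
\end{theorem}

\begin{remark}
On a compact cell, \eqref{main} would hold without the factor $\jx$, and the power series built below would converge. On $\Omega$, each order costs one such factor. As in \cite{Ki}, we pay for the unbounded direction with a cut-off that spreads with the parameter. Here the cut-off is $e^{-|x|/R}$. It can be applied a number of times proportional to $R$ before the exponential decay is used up, and each application costs a factor $CR$. This dictates the scale $R\sim|\zeta|^{-1}$ and the size of the error in \eqref{cgo}.
\end{remark}

\subsection{Formal solutions}
Let $\Pi$, $a_0$ and $U_0$ be given by Corollary \ref{cor1} at $z_0$, with $U_0$ open and relatively compact. Replacing $Y$ by $Y\cap U_0$, which is still horizontal, we may apply \eqref{main} at every point of $Y$. Since $\jx e^{-|x|/R}\leq2R$ for $R\geq1$, we get
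\begin{equation}\label{cut}
\norm u_{a-1/R}\leq CR\,|P(z)u|_a\qquad\text{if }\Pi u=0,\quad z\in Y,\quad R\geq1,\quad1/R\leq a\leq a_0 .
\end{equation}
Let $X$ be the space of $u\in H^2(\Omega)$ such that $\norm u_a<\infty$ for all $a<a_0$. Boundedness and convergence in $X$ refer to all these norms. Note that $|B(z)u|_a\leq C\norm u_a$.

Fix $\psi^0\in\ker P(z_0)\setminus\{0\}$. For $z\in Y$, the map $\Pi:\ker P(z)\to\ker P(z_0)$ is injective between spaces of equal dimension. Hence there is a unique $\psi_0(z)\in\ker P(z)$ with $\Pi\psi_0(z)=\psi^0$. We put $\psi_{-1}=\psi_{-2}=0$.

\begin{lemma}\label{l2}
There exist maps $\psi_j:Y\to X$, $j\geq1$, such that $\Pi\psi_j=0$ and
\begin{equation}\label{chain}
P(z)\psi_j(z)+B(z)\psi_{j-1}(z)+\psi_{j-2}(z)=0,\qquad z\in Y .
\end{equation}
\end{lemma}

\begin{proof}
For each $z\in Y$ we fix, once and for all, a sequence $z_n$ as in the definition of a horizontal set. We put $\tau_n:=s_n-s$ and
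\[
d_n\psi:=\tau_n^{-1}(\psi(z_n)-\psi(z)).
\]
Let $j\geq0$. Assume that $\psi_0,\dots,\psi_j$ have been constructed on $Y$, and that $d_n\psi_i\to(i+1)\psi_{i+1}(z)$ in $X$ for all $z\in Y$ and all $i<j$. This is true for $j=0$. By \eqref{main}, \eqref{cut} and \eqref{chain}, the maps $\psi_0,\dots,\psi_j$ are bounded from $Y$ to $X$.

Subtract equation \eqref{chain} at $z$ from the same equation at $z_n$ and divide by $\tau_n$. Since $B(z_n)-B(z)=2\tau_n$, we find
\begin{equation}\label{dq}
-P(z)d_n\psi_j=\frac{P(z_n)-P(z)}{\tau_n}\psi_j(z_n)+B(z)d_n\psi_{j-1}+2\psi_{j-1}(z_n)+d_n\psi_{j-2}.
\end{equation}
The operator $\tau_n^{-1}(P(z_n)-P(z))-B(z)$ is the multiplication by a matrix function with sup norm $O(|\tau_n|+|\lambda_n-\lambda|/|\tau_n|)$, which tends to $0$. Hence the right side of \eqref{dq} is bounded in $|\cdot|_a$ for every $a<a_0$. As $\Pi d_n\psi_j=0$, estimate \eqref{cut} shows that $d_n\psi_j$ is bounded in $X$. In particular $\psi_j(z_n)\to\psi_j(z)$ in $X$.

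It follows that the right side of \eqref{dq} converges, in each norm $|\cdot|_a$ with $a<a_0$, to
\[
B\psi_j+jB\psi_j+2\psi_{j-1}+(j-1)\psi_{j-1}=(j+1)(B\psi_j+\psi_{j-1}),
\]
evaluated at $z$. Applying \eqref{cut} to differences, we see that $d_n\psi_j$ is a Cauchy sequence for every norm of $X$. We call its limit $(j+1)\psi_{j+1}(z)$. Then $\Pi\psi_{j+1}=0$ and \eqref{chain} holds at order $j+1$. This equation also shows that $\psi_{j+1}(z)\in H^2(\Omega)$, which completes the induction.
\end{proof}

\subsection{Completion of the proof}\ \\
\textbf{Proof of Theorem \ref{t4}.}
We now work at $z=z_0$, and we put $a_1:=a_0/2$. For $R\geq1$ and $1\leq j\leq a_1R/2$, \eqref{cut} and \eqref{chain} give
\[
\norm{\psi_j}_{a_1-j/R}\leq CR\big(\norm{\psi_{j-1}}_{a_1-(j-1)/R}+\norm{\psi_{j-2}}_{a_1-(j-2)/R}\big).
\]
By induction, there is $C_1\geq1$, independent of $j$ and $R$, such that
\begin{equation}\label{gev}
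\norm{\psi_j}_{a_1/2}\leq\norm{\psi_j}_{a_1-j/R}\leq(C_1R)^j\norm{\psi^0}_{a_1},\qquad0\leq j\leq a_1R/2 .
\end{equation}
For small $\zeta\neq0$, we choose
\[
R:=\frac1{2C_1|\zeta|},\qquad J:=\lfloor a_1R/2\rfloor,\qquad u_\zeta:=\sum_{j=0}^J\zeta^j\psi_j .
\]
By \eqref{pencil} and \eqref{chain},
\[
P(k^0+(s_0+\zeta)\theta,\lambda_0)u_\zeta=\zeta^{J+1}(B\psi_J+\psi_{J-1})+\zeta^{J+2}\psi_J .
\]
By \eqref{gev}, the norm $|\cdot|_{a_1/2}$ of this function is at most $C2^{-J}\leq Ce^{-c/|\zeta|}$. This proves the second estimate in \eqref{cgo}. Finally $\Pi u_\zeta=\psi^0$, so
\[
\norm{\psi^0}^2=(u_\zeta,\psi^0)\leq\norm{\varrho u_\zeta}\,\norm{\varrho^{-1}\psi^0}.
\]
The last norm is finite, and the first estimate follows.\qed

\section{Absolute continuity result}\label{s5}

We start with an elementary lemma, in the spirit of the theory of contingents \cite[Chapter IX]{Sa}.

\begin{lemma}\label{l3}
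A set $A\subset\R^2$ which is not thin contains a nonempty horizontal set.
\end{lemma}

\begin{proof}
Subsets and countable unions of thin sets are thin. For $z=(s,\lambda)$ and $n\geq1$, consider the open set
\[
\mathcal C_n(z):=\{z'=(s',\lambda'):\ |z'-z|<1/n,\ n|\lambda'-\lambda|<|s'-s|\}.
\]
Let $A_n$ be the set of $z\in A$ such that $A\cap\mathcal C_n(z)$ is thin, and let $O_n:=\bigcup_{z\in A_n}\mathcal C_n(z)$. By the Lindel\"of property, $O_n$ is the union of countably many of these sets, so $A\cap O_n$ is thin.

Two points of $A_n\setminus O_n$ at distance less than $1/n$ satisfy $|s'-s|\leq n|\lambda'-\lambda|$. Hence every subset of $A_n\setminus O_n$ of diameter less than $1/n$ lies in a Lipschitz graph $s=\sigma(\lambda)$. It follows that $A_n$ is thin, and that $Y:=A\setminus\bigcup_nA_n$ is not empty. For $z\in Y$ and $n\geq1$, the set $A\cap\mathcal C_n(z)$ is not thin, so it meets $Y$. Thus $Y$ is horizontal.
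\end{proof}

\noindent\textbf{Proof of Theorem \ref{t2}.}
The points $(s,\lambda)$ for which $(k^0+s\theta,\lambda)$ is not regular lie on countably many lines $s=\mathrm{const}$ and parabolas $\lambda=|k^0+m+s\theta|^2$. They form a thin set.

Suppose that $\mathcal Z$ is not thin. By Corollary \ref{cor1}, there is an integer $l\geq1$ such that the set of regular points with $\dim\ker P(z)=l$ is not thin. By Lemma \ref{l3}, it contains a nonempty horizontal set $Y$. We apply Theorems \ref{t3} and \ref{t4} at a point of $Y$, and we insert $u_\zeta$ in \eqref{low}. After decreasing $\eta$, we obtain a holomorphic function $D\not\equiv0$ with
\[
|D(\zeta)|\leq Ce^{-c/|\zeta|},\qquad|\zeta|<\eta,\ \im\zeta>0 .
\]
The function $F(\xi):=D\big(-(\xi+2i/\eta)^{-1}\big)$ is holomorphic near the closed upper half-plane, where it satisfies $|F(\xi)|\leq Ce^{-c|\xi|}$. Therefore
\[
\int_\R\frac{\log|F(\xi)|}{1+\xi^2}\,d\xi=-\infty .
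\]
A bounded holomorphic function with this property vanishes identically \cite[Chapter III]{Ko}. This contradicts $D\not\equiv0$.\qed

\medskip
\noindent\textbf{Proof of Theorem \ref{t1}.}
We take $N=1$, $\mathcal O=\C$ and $q(\lambda)=V_1-\lambda(w-1)$.

We first show that $H(k)$ has no singular continuous spectrum for any real $k$. Let $g\in L^2(\Omega)$ have bounded support, and let $\lambda_0\in\R$ be neither a threshold nor an eigenvalue of $H(k)$. We claim that $\norm{\varrho(H(k)-\lambda)^{-1}g}$ is bounded for non real $\lambda$ near $\lambda_0$. Otherwise this norm takes values $c_n\to\infty$ along a sequence $\lambda_n\to\lambda_0$. The functions $u_n:=c_n^{-1}(H(k)-\lambda_n)^{-1}g$ satisfy $\norm{\varrho u_n}=1$ and $P(k,\lambda_n)u_n=c_n^{-1}wg$. Taking the imaginary part of the scalar product with $u_n$, we get
\[
|\im\lambda_n|\,(wu_n,u_n)\leq c_n^{-1}|(wg,u_n)|\leq Cc_n^{-1}.
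\]
Corollary \ref{cor2} then shows that $\lambda_0$ is an eigenvalue, a contradiction.

By the claim, the spectral measure of $g$ has a bounded density near $\lambda_0$. Its singular part is therefore carried by the countable set of thresholds and eigenvalues. Such functions $g$ are dense, so $H(k)$ has no singular continuous spectrum.

Now let $\mathcal N\subset\R$ be a Borel set of Lebesgue measure zero. By the previous step, the spectral projection $E_{H(k)}(\mathcal N)$ vanishes unless $\mathcal N$ contains an eigenvalue of $H(k)$. On a line $k=k^0+s\theta$, Theorem \ref{t2} shows that this can only happen for $s$ in a countable union of sets $\sigma(\mathcal N)$ with $\sigma$ Lipschitz. This union has measure zero. For $f\in L^2(\R^{d+p})$, we have by \cite[Theorem XIII.85]{RS}
\[
\norm{E_H(\mathcal N)f}^2=\int_{\mathbb B}\norm{E_{H(k)}(\mathcal N)f_k}^2\,dk,
\]
where the norms carry the weight $w$. The integrand is measurable and vanishes almost everywhere on each line parallel to $\theta$. By Tonelli's theorem, $E_H(\mathcal N)=0$.\qed

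\section{Applications}\label{s6}

\subsection{Application to acoustic waveguides}
We prove Corollary \ref{c1}. The Liouville transform $u\mapsto b^{1/2}u$ is unitary from $L^2(w\,dx\,dy)$ onto $L^2(wb^{-1}dx\,dy)$ and preserves $H^2$. It carries $-w^{-1}\dive(b\nabla\,\cdot)$ to
\[
(w/b)^{-1}(-\Delta+V_1),\qquad V_1:=b^{-1/2}\Delta(b^{1/2}).
\]
Both $V_1$ and $w/b-1$ are $O(\jx^{-1-\delta})$, so Theorem \ref{t1} applies.\qed

\subsection{Application to the Maxwell operator}
We prove Corollary \ref{c2}. The reduction to a matrix Schr\"odinger equation is the one used in \cite{CP,Mo,FK2}, and we recall it for completeness.

We realize the fiber $\mathcal M(k)$ on fields that are square integrable on a period cell and become periodic after multiplication by $e^{-ik\cdot y}$. Let $f_1,f_2$ be smooth fields of this kind with bounded support in $x$. The pairs $g:=(\varepsilon^{-1}f_1,\mu^{-1}f_2)$ are dense. For $\omega\neq0$, the equation $(\mathcal M(k)-\omega)(\bE,\bH)=g$ reads
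\[
\curl\bH=-i\omega\varepsilon\bE-if_1,\qquad\curl\bE=i\omega\mu\bH+if_2 .
\]
With $\mathbf a:=\nabla\log\varepsilon$, it implies $\dive\bE=-\mathbf a\cdot\bE-(\omega\varepsilon)^{-1}\dive f_1$, and a similar identity for $\bH$. The curl and the divergence of both fields thus lie in $L^2$. Hence the fields are in $H^1$, and then in $H^2$ by the same argument. We use
\[
-\Delta=\curl\curl-\nabla\dive,\qquad\nabla(\mathbf a\cdot\bE)=(\mathbf a\cdot\nabla)\bE+(\bE\cdot\nabla)\mathbf a+\mathbf a\times\curl\bE .
\]
Up to terms involving only $f_1$ and $f_2$, this gives
\[
-\Delta\bE-(\mathbf a\cdot\nabla)\bE=\omega^2\varepsilon\mu\bE+(\bE\cdot\nabla)\mathbf a+i\omega\varepsilon^{-1}\nabla(\varepsilon\mu)\times\bH .
\]
The left side equals $\varepsilon^{-1/2}(-\Delta+\varepsilon^{-1/2}\Delta\varepsilon^{1/2})(\varepsilon^{1/2}\bE)$. The equation for $\bH$ is obtained by the substitution $(\bE,\bH,\varepsilon,\mu)\mapsto(\bH,-\bE,\mu,\varepsilon)$. Consequently
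\begin{equation}\label{max}
u:=e^{-ik\cdot y}(\varepsilon^{1/2}\bE,\mu^{1/2}\bH)\qquad\text{solves}\qquad P(k,\omega^2)u=g_\omega .
\end{equation}
Here $N=6$, $V_0=0$, and $q$ is a polynomial in $\omega$ with coefficients $O(\jx^{-1-\delta})$. The source $g_\omega$ has a fixed bounded support and is bounded in $L^2$, locally uniformly in $\omega\neq0$. On each half-plane $\pm\re\omega>0$, near the real axis, we write $\omega=\pm\sqrt\lambda$. Then $P$ has the form \eqref{P} with $\mathcal O=\{\re\lambda>0\}$.

Let $\omega_0\neq0$ be real. Assume that it is not an eigenvalue of $\mathcal M(k)$ and that $\omega_0^2$ is not a threshold. Suppose that $\norm{\varrho u}=c_n\to\infty$ along a sequence of non real $\omega_n\to\omega_0$, and let $u_n$ be the corresponding functions \eqref{max} divided by $c_n$. Since $\mathcal M(k)$ is self-adjoint, $|\im\omega_n|\norm{u_n}^2\leq Cc_n^{-1}$. Hence Corollary \ref{cor2} applies with $\lambda_n=\omega_n^2$. The limit defines a nonzero square integrable field. Passing to the limit in the first order system shows that it is an eigenfunction of $\mathcal M(k)$ for $\omega_0$, a contradiction. As in Section \ref{s5}, it follows that $\mathcal M(k)$ has no singular continuous spectrum.

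Finally, by \eqref{max} with $g=0$, every eigenvalue $\omega\neq0$ of $\mathcal M(k)$ satisfies $\ker P(k,\omega^2)\neq\{0\}$. The map $\omega\mapsto\omega^2$ preserves sets of measure zero. We apply Theorem \ref{t2} for both signs of $\omega$, and we conclude as in the last step of the proof of Theorem \ref{t1}.\qed

\subsection{Ballistic motion of guided states}
Here $w=1$, so that $P(k,\lambda)=H(k)-\lambda$. We first show that the group velocity of guided modes rarely vanishes.

\begin{lemma}\label{l4}
Fix $k^0$. For all but countably many non threshold points $z\in\mathcal Z$, we have $(B(z)\psi,\psi)\neq0$ for every nonzero $\psi\in\ker P(z)$.
\end{lemma}

\begin{proof}
By Theorem \ref{t2}, these points form a countable union of sets $A$, each contained in one Lipschitz graph $s=\sigma(\lambda)$, on which $\dim\ker P$ is constant. Each $A$ has countably many isolated points. Let $z\in A$ be the limit of points $z_n\in A\setminus\{z\}$, and let $0\neq\psi\in\ker P(z)$. We use Corollary \ref{cor1} at $z$. For large $n$ there is $\psi^{(n)}\in\ker P(z_n)$ with $\Pi\psi^{(n)}=\psi$, and $\norm{\psi^{(n)}}_{a_0}\leq C$. Applying \eqref{main} to $\psi^{(n)}-\psi$, we see that $\psi^{(n)}\to\psi$ in $H^1$.

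By self-adjointness, $((P(z_n)-P(z))\psi^{(n)},\psi)=0$, that is
\[
(\lambda_n-\lambda)(\psi^{(n)},\psi)=(s_n-s)\big((B(z)+s_n-s)\psi^{(n)},\psi\big).
\]
We have $\lambda_n\neq\lambda$ and $|s_n-s|\leq\mathrm{Lip}(\sigma)|\lambda_n-\lambda|$. In the limit, $\norm\psi^2\leq\mathrm{Lip}(\sigma)|(B(z)\psi,\psi)|$.
\end{proof}

\noindent\textbf{Proof of Corollary \ref{c3}.}
We follow the standard argument for periodic operators, see \cite{AK}. Approximating $\theta\cdot y$ by bounded smooth functions, we obtain the Heisenberg equation
\[
e^{iTH}(\theta\cdot y)e^{-iTH}f=(\theta\cdot y)f+\int_0^Te^{i\tau H}(2\theta\cdot D_y)e^{-i\tau H}f\,d\tau .
\]
The Floquet transform of the last term is $TA_T(k)$, where
\[
A_T(k):=\frac1T\int_0^Te^{i\tau H(k)}B_ke^{-i\tau H(k)}f_k\,d\tau,\qquad B_k:=2\theta\cdot(D_y+k).
\]
If the conclusion fails, then $\int_{\mathbb B}\norm{A_{T_n}(k)}^2dk\to0$ for some $T_n\to\infty$. Along a subsequence, $A_{T_n}(k)\to0$ for almost every $k$.

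By Fubini's theorem, there is a line $k^0+\R\theta$ containing uncountably many $k$ at which both this convergence and the hypothesis on $f_k$ hold. By Lemma \ref{l4}, for one of them there is an eigenvalue $\lambda$ of $H(k)$ such that the projection $\psi$ of $f_k$ onto the eigenspace satisfies $(B_k\psi,\psi)\neq0$. The mean ergodic theorem gives
\[
(A_T(k),\psi)=\frac1T\int_0^T\big(e^{-i\tau(H(k)-\lambda)}f_k,B_k\psi\big)\,d\tau\longrightarrow(\psi,B_k\psi)\neq0 .
\]
This contradicts $A_{T_n}(k)\to0$.\qed

\end{document}
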